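\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\e}{\varepsilon}
\def\zz{\mathbb{Z}}
\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{stheorem}{Theorem}[section]
\newtheorem{scorollary}[stheorem]{Corollary}
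\newtheorem{slemma}[stheorem]{Lemma}

\begin{document}
\title[The pseudo-rational locus]{The pseudo-rational locus of an excellent ring is open}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be an excellent ring, of any characteristic and any dimension. We show that the primes at which $R$ is
pseudo-rational, in the sense of Lipman and Teissier, form an open subset of $\Spec(R)$. We also show that over an
excellent normal domain with a dualizing complex, multiplier modules commute with localization and are computed on a
single blow-up. It follows that multiplier ideals and Lipman's adjoint ideals define coherent sheaves, and that the
Kawamata log terminal locus of a pair is open.
\end{abstract}
\maketitle

\section*{introduction}

By the work of Grothendieck \cite{Gr}, the regular, normal and Cohen-Macaulay loci of an excellent ring are open.
Rotthaus and \c Sega \cite{RS} carried the results on depth over to graded modules. Between the regular rings and the
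normal Cohen-Macaulay rings lie the rational singularities, for which Lipman and Teissier \cite{LT} found a definition
that does not refer to a resolution. An excellent local ring $(R,\m)$ of dimension $d$ is \emph{pseudo-rational} if it
is normal and Cohen-Macaulay and the map
$$H^d_\m(R)\longrightarrow H^d_{\pi^{-1}(\m)}(Y,\mathcal O_Y)$$
is injective for every proper birational $\pi\colon Y\to\Spec(R)$ with $Y$ normal.

We prove that for every excellent ring $R$ the pseudo-rational locus:
$$U_{PR}(R)=\{\p\in\Spec(R)\mid R_\p\ \text{is pseudo-rational}\}$$
is open. Each $Y$ imposes an open condition, and the difficulty is that there are infinitely many of them. We show
that one suffices. More precisely, if $R$ is an excellent normal domain with a dualizing complex, then the
Grauert-Riemenschneider module:
$$\bigcap_Y\Gamma(Y,\omega_Y)\subseteq\omega_R$$
commutes with localization and equals one of the terms of the intersection. The same is true for multiplier modules
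and multiplier ideals with rational exponents.

These statements follow from resolution of singularities, so they are known in characteristic zero \cite{T1} and in
dimension at most three \cite{CP}. Blickle, Schwede and Tucker \cite[\S2.4]{BST} point out that the quasi-coherence of
multiplier ideals depends on such a theory. The closest results without resolution concern characteristic $p$ and
assume that Frobenius is pure. Lyu \cite{Ly} proves openness of the locus of $F$-pure birational derived splinters for
large classes of rings, and asks what happens without $F$-purity. Canton \cite{Ca} proves coherence for a multiplier
ideal defined by all real valuations on a strongly $F$-regular $F$-finite scheme. Related loci and ideals are treated
in \cite{Ve}, \cite{DT} and \cite{BMP}. We use resolution only at primes of residue characteristic zero.

The proof starts from infinitely many prime divisors that violate the desired inequality. As in \cite{JM} and
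\cite{Ca}, we pass to a limit semivaluation, and the problem is to recover a prime divisor from it. We rely on two
facts. First, the log discrepancy of a prime divisor can be read off from the norm of a linear functional on a
perfectoid cover. This norm makes sense for compact sets of semivaluations, and it changes in a controlled way when
such a set is enlarged or cut. Second, a Lipschitz function with suitable integrality properties is piecewise affine.
Together these facts allow us to minimize log discrepancies one variable at a time.

Section 1 collects facts on prime divisors and valuations. Section 2 introduces the functional and proves the
estimates for its norm.

Section 3 shows that on a polydisc the minimum of a log discrepancy function is attained at a prime divisor. This is
the central step.

In Section 4 we use Gabber's local uniformization theorem to pass from an arbitrary excellent ring to a polydisc, and
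we prove that multiplier modules localize. The openness of $U_{PR}(R)$ is deduced in Section 5. The last section gives
applications to multiplier ideals and to graded rings.

\section{basic facts}

A \emph{semivaluation} on a ring $R$ is a map $w\colon R\to\rr\cup\{\infty\}$ which is induced by a real valuation on
the residue field at a prime. We write $H(w)$ for the completion of this field. If $R'$ is a union of finite free
$R$-algebras and $f\in R'$, then $w(f)$ denotes the minimum over all extensions of $w$. It equals $\min_k w(c_k)/k$,
where $T^n+c_1T^{n-1}+\dots+c_n$ is a characteristic polynomial of $f$.

Dualizing complexes may be understood pointwise, so that every homomorphic image of a Gorenstein ring has one.
Completions and algebras essentially of finite type carry the induced dualizing complexes.

\subsection{General remarks}\label{general}

Let $R$ be an excellent normal domain with a dualizing complex and fraction field $K$. Put
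$\omega_K=\omega_R\otimes K$. A \emph{prime divisor} over $R$ is a real valuation $E$ on $K$ whose ring $O_E$ is a
discrete valuation ring essentially of finite type over $R$. We do not normalize the value of a uniformizer $\pi_E$.
If $\eta\in\omega_K$ is $g$ times a generator of $\omega_{O_E}$, its \emph{log discrepancy} is
$$A(\eta;E)=E(g)+E(\pi_E).$$
Thus $A(\eta;E)>0$ if and only if $\eta\in\omega_{O_E}$. When $R$ is regular and $\eta$ generates $\omega_R$ at the
center of $E$, we write $A_R(E)$. The following facts are standard.
\begin{enumerate}[\quad\rm(a)]
\item If $R$ is regular, then $A_R(E)=(1+\length\Omega_{O_E/R})E(\pi_E)$. Moreover, $A_R(E)\ge\sum E(x_i)$ for every
regular system of parameters $x_i$ at the center of $E$.
\item If $R$ is regular of dimension at most two, then $E(f)\le\ord(f)A_R(E)$, where the order is taken at the center
of $E$.
\item If $R$ is local, the prime divisors centered at the maximal ideals of $R$ and of $\widehat R$ correspond
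bijectively. Completed valuation rings and log discrepancies are preserved.
\end{enumerate}

\begin{lemma}\label{trace}
Let $K'$ be a finite reduced $K$-algebra and $\xi\in\omega_{K'}=\Hom_K(K',\omega_K)$. If $E'$ runs through the
extensions of $E$ to $K'$, then
$$\min_{E'}A(\xi;E')=\inf_{0\ne f\in K'}\bigl(A(\xi(f);E)-E(f)\bigr).$$
\end{lemma}

\begin{proof}
After completing at $E$ we may treat each $E'$ separately. After scaling $\xi$ we may assume $A(\xi;E')=0$, so that
$\xi$ generates $\Hom(\m_{E'},\omega_{O_E})$. Then $E'(f)>-E(\pi_E)$ implies $A(\xi(f);E)\ge0$. Scaling by powers of
$\pi_E$ gives $A(\xi(f);E)\ge E'(f)$ for all $f$. Since $\xi\notin\Hom(O_{E'},\omega_{O_E})$, some $f$ satisfies
$A(\xi(f);E)\le0\le E'(f)$.
\end{proof}

\subsection{A Noether normalization}\label{noether}

Let $k$ be a field of characteristic $p>0$. By a \emph{coefficient datum} $(\Lambda,y_0,B)$ we mean one of two things:
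the ring $\Lambda=k[[y_0]]$ with a $p$-basis $B$ of $k$, or a Cohen ring $\Lambda$ of $k$ with $y_0=p$ and a lifting
$B\subseteq\Lambda$ of a $p$-basis.

\begin{lemma}\label{normalization}
Let $(R,\q,k)$ be an excellent normal local domain of dimension $r+1$ with completion $S$. Let $\n$ be a nonmaximal
prime of $S$ with $S_\n$ regular. If $p\ne0$ in $R$, assume $p\notin\n$. Then there are a coefficient datum and a
subring $Q=\Lambda[[y_1,\dots,y_r]]\subseteq S$ such that:
\begin{enumerate}[\quad\rm(1)]
\item $B\subseteq R$ and $y_0,\dots,y_r\in R\smallsetminus\n$.
\item $S$ is finite over $Q$, and \'etale at $\n$.
\item $\Frac S=(\Frac Q)(\zeta)$ for some $\zeta\in\q S$ whose minimal polynomial $G$ satisfies $G'(\zeta)\notin\n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every lifting of a $p$-basis lies in a coefficient ring. Choose parameters $x_0,\dots,x_r$ of $R$, with $x_0=p$ if
$p\neq0$.

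Suppose $p\ne0$ and choose any lifting $B\subseteq R$. The space $\widehat\Omega_{S/\Lambda}\otimes k(\n)$ has a basis
$dg_1,\dots,dg_r$ with $g_j\in\q$. For large $l$, the elements $p$ and $y_j=x_j+p^lg_j$ are parameters and the $dy_j$
are again a basis.

Suppose $p=0$. The Cohen-Gabber theorem \cite[Exp.~IV, 2.1.1]{ILO} makes $S/\n$ finite and generically \'etale over a
power series ring over a coefficient field. Lift this field to $S$. Since $S_\n$ is regular,
$\widehat\Omega_{S/k}\otimes k(\n)$ has dimension at most $r+1$. Write $S$ as a quotient of a power series ring over
$k$. Changing $B$ modulo the $l$th power of the maximal ideal changes the Jacobian matrix modulo the $(l-1)$st power.
For large $l$ a minor outside $\n$ stays outside $\n$, so we may assume $B\subseteq R$. Choose generators
$dg_0,\dots,dg_r$ with $g_j\in\q$, and $s\in\q\smallsetminus\n$. Put $y_j=x_j^p+s^{pl}g_j$ with $l$ large.

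In either case we get $y_j\notin\n$ by adding $p^l$, respectively $s^{pl}$, if necessary. Now $S$ is unramified over
$Q$ at $\n$, hence \'etale by \cite[(18.10.1)]{Gr}. The fiber of $S$ over $\n\cap Q$ has $k(\n)$ as a factor. Choose
$\zeta\in\q S$ which is a nonzero primitive element in this factor and zero in the others. Its characteristic
polynomial $G$ has $G'(\zeta)\notin\n$, so it is the minimal polynomial.
\end{proof}

\subsection{The unit disc}\label{disc}

Let $H$ be a complete discretely valued field with value group in $\qq$. The \emph{disc} over $H$ is the space of
semivaluations $w$ on $H[y]$ which extend the valuation of $H$ and satisfy $w(y)\ge0$. It is a compact tree
\cite[\S4.2]{Be}, ordered by pointwise comparison. A connected subset contains the path between any two of its points.

Let $\phi\in O_H[y]$ be monic and irreducible, with a root $\alpha$, and let $\gamma\ge0$. The set
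$\{w(\phi)\ge\gamma\}$ has a least element $[\phi,\gamma]$, which is given by a closed disc about $\alpha$ in
$\overline H$. The residually transcendental points are the $[\phi,\gamma]$ with $\gamma\in\qq$. The \emph{degree} of
$[\phi,\gamma]$ is the least degree over $H$ of an element of this closed disc. If it equals $\deg\phi$, we call
$\phi$ \emph{minimal} for the point, following \cite{APZ}.

Suppose that $\phi$ is minimal for $w=[\phi,\gamma]$. A polynomial $g$ of smaller degree has no root in the closed
disc, so $w(g)$ is the value of $g(\alpha)$. If $\deg g_\nu<\deg\phi$ for all $\nu$, then
\begin{equation}\label{expansion}
w\Bigl(\sum g_\nu\phi^\nu\Bigr)=\min_\nu\bigl(w(g_\nu)+\nu\gamma\bigr).
\end{equation}
In particular, the value group of $w$ is generated by $\gamma$ and the value group of $H(\alpha)$.

If $\deg\phi>1$, the $\gamma$ for which $\phi$ is minimal form an interval $(\gamma_\phi,\infty)$ with
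$\gamma_\phi\in\qq$. Indeed, the values of $\alpha-\beta$, for $\beta$ of smaller degree, are bounded above and lie in
a discrete group. If $\deg\phi=1$ we put $\gamma_\phi=0$.

\section{Log discrepancies of compact sets}

In this section and the next we fix a coefficient datum and put $P=\Lambda[y_1,\dots,y_r]$. A \emph{point} is a
semivaluation $w\ge0$ on $P$ with $w(y_0)=1$ and all $w(y_i)<\infty$.

Let $P_\infty$ be obtained from $P$ by adjoining compatible $p$-power roots of $y_0,\dots,y_r$ and of the elements of
$B$. It is free over $P$ on the monomials with exponents in $[0,1)$. Let
$$\Psi\colon P_\infty\longrightarrow P$$
be the coefficient of $1$. The \emph{loss} of a linear functional $\psi$ at $w$ is the least $c$ such that
$w(\psi f)\ge w(f)-c$ for all $f$. We write $a(w)\in[0,\infty]$ for the loss of $\Psi$ at $w$. In characteristic $p$
this is in essence the log discrepancy of \cite{Ca}, which goes back to Cascini, Musta\c t\u a and Schwede. In mixed
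characteristic $\Psi$ is a normalized trace in the sense of Tate.

The completion of $P_\infty[1/y_0]$ is the ring of a perfectoid polydisc. Let $\cB$ be this ring or a rational
localization of it. By a point of $\cB$ we mean a point of its Berkovich spectrum. We use the following facts from
\cite[Theorem 6.3 and Corollary 6.7]{Sc}. The ring $\cB$ is perfectoid. Its tilt $\cB^\flat$ is a perfect ring with a
multiplicative map $x\mapsto x^\sharp$ to $\cB$, and
\begin{equation}\label{sharp}
\Bigl(\sum x_i\Bigr)^\sharp=\lim_{n}\Bigl(\sum (x_i^{1/p^n})^\sharp\Bigr)^{p^n}.
\end{equation}
Composition with $\sharp$ identifies the points of $\cB$ and $\cB^\flat$. For $f\in\cB$ and $L\in\rr$ there is
$x\in\cB^\flat$ with
\begin{equation}\label{approx}
\alpha(f-x^\sharp)\ge\tfrac12+\min(\alpha(f),L)\quad\text{for all points $\alpha$ of $\cB$}.
\end{equation}

\subsection{A formula for the log discrepancy}

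The next proof is in the spirit of the estimates of differents in \cite{Fa}; compare also \cite{T2}.

\begin{proposition}\label{formula}
Let $w$ be a point such that $H(w)$ is discretely valued, with residue field finitely generated over $k$. Then
$a(w)<\infty$ if and only if $w$ is a prime divisor over $P$. In that case
$$a(w)=A_P(w)-\sum_{i=0}^rw(y_i).$$
\end{proposition}

\begin{proof}
Let $e$ be the transcendence degree of the residue field over $k$. Then $e\le r$, with equality exactly when $w$ is a
prime divisor.

A cofinite subset of $B$ remains $p$-independent in the residue field. Adjoining all its $p$-power roots to the
valuation ring of $H(w)$ gives a discrete valuation ring with the same uniformizer and with an orthonormal basis of
monomials. The corresponding extension of $\Lambda$, followed by completion, therefore changes neither $a(w)$ nor $e$.
By \ref{general}(a) it does not change $A_P(w)$. So we may assume that $B$ is finite.

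For a power $q$ of $p$ let $P'=P[T_1,\dots,T_m]$, where the $T_i$ are the $q$th roots of the $m=r+1+|B|$ chosen
elements. The ring $P'$ is regular. The coefficient $\Theta$ of $\prod T_i^{q-1}$ generates $\Hom_P(P',P)$, and
$\Psi(f)=\Theta(f\prod T_i^{q-1})$. If $w$ is a prime divisor, Lemma \ref{trace} shows that the loss of $\Psi|_{P'}$
is
\begin{equation}\label{level}
A_P(w)-\Bigl(1-\frac1q\Bigr)\sum w(y_i)-\min_{w'}A_{P'}(w'),
\end{equation}
where $w'$ extends $w$. In particular $a(w)<\infty$.

Now assume only that $a(w)<\infty$. The pairing $\Psi(fg)$ on $H(w)\otimes P'$ is perfect and vanishes on nilpotents,
so this algebra is a product of fields. Fix a small $\e>0$. Choose $q$ and a factor $K'=H(w')$ such that
$p\sum w'(T_i)<\e$ and the loss of $\Psi$ on $K'$ exceeds $a(w)-\e$. Let $\Psi'\colon K'\otimes_{P'}P_\infty\to K'$ be
the coefficient of $1$. Since $\Psi'$ is $K'$-linear, losses add under composition with it. Hence $\Psi'$ has loss less
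than $\e$. Therefore, if $f=\sum c_\nu T^\nu$ with $c_\nu\in K'$ and $\nu\in[0,1)^m$, then
\begin{equation}\label{orth}
w'(c_\nu T^\nu)\ge w'(f)-\e\quad\text{and}\quad w'(c_\nu)\ge w'(f)-2\e .
\end{equation}

Let $O'$ be the valuation ring of $K'$. If $e<r$, then $O'/pO'$ is generated by $p^{m-1}$ elements over its subring of
$p$th powers. So there is a relation $\sum c_\beta^pT^\beta\in pO'$, with $\beta\in\{0,\dots,p-1\}^m$, all
$c_\beta\in O'$, and some $c_\beta$ a unit. Then $f=\sum c_\beta T^{\beta/p}$ has $w'(f)\ge1/p$, contrary to
\eqref{orth}. Thus $w$ is a prime divisor.

Let $x\in O_{w'}$ and write $x=g_1/g_2^p$ with $g_i\in P'$. By \eqref{approx} for $g_1$, there is
$f\in K'\otimes_{P'}P_\infty$ with $w'(x-f^p)\ge1/2$. Expand $f^p$ modulo $p$, apply $\Psi'$ and use \eqref{orth}.
This gives
$$x=\sum c_\beta^pT^\beta+x',\qquad w'(c_\beta)\ge-2\e,\qquad w'(x')\ge1/3.$$
Choose $\varpi,\vartheta\in P'$ with values in $[2\e,3\e]$ and $[1/4,1/3]$, respectively. Multiplying by $\varpi^p$ and
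differentiating, we see that $\Omega=\Omega_{O_{w'}/P'}$ satisfies $\varpi^p\Omega\subseteq\vartheta\Omega$. Hence
$\varpi^p\Omega=0$. The module $\Omega$ has $m$ generators, which come from a uniformizer and a $p$-basis of the
residue field. By \ref{general}(a) we get $A_{P'}(w')\le(3pm+1)\e$, and the formula follows from \eqref{level}.
\end{proof}

\subsection{Compact sets}

Fix a nonzero $h\in P$ divisible by $y_1\cdots y_r$, and an integer $N>0$ such that the compact space
$$X=\{w\mid w(h)\le N\}$$
is not empty. Put $\cA=P[1/y_0h]$. From now on $\cB$ is the rational localization defined by $w(h)\le N$; it contains
$\cA\otimes_PP_\infty$ as a dense subring.

For a nonempty compact set $U\subseteq X$, let $U(f)$ be the minimum of $\alpha(f)$ over the points $\alpha$ of $\cB$
above $U$. Let $a(U)$ be the least $c$ such that
$$U(\Psi f)\ge U(f)-c\quad\text{for all}\quad f\in\cA\otimes_PP_\infty.$$

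Put $P_j=\Lambda[y_1,\dots,y_j]$ and $F_j=\Frac P_j$. A \emph{divisor of level $j$} is a prime divisor $u$ over $P_j$
with $u(y_0)=1$. We write $\Gamma_u$ for its value group and $X_u$ for the set of points of $X$ above it, and we put
$\cA_u=\cA\otimes_{P_j}F_j$. There is just one divisor of level $0$, and for it $X_u=X$. Note that restricting a point
to $P_j$ does not increase $a$.

A compact set $U\subseteq X_u$ is \emph{convex in $X_u$} if it contains every $w\in X_u$ such that $w(f)\ge U(f)$ for
all $f\in\cA_u$. In that case $U$ is the spectrum of the completion of $\cA_u$ with respect to $U(\cdot)$.

\begin{lemma}\label{fiber}
Let $u$ be a divisor of level $j$ with $X_u\ne\emptyset$. Then $a(X_u)\le A_{P_j}(u)+N$. Moreover, the ring
$R_u=O_u[y_{j+1},\dots,y_r,y_0^N/h]$ contains every $f\in\cA_u$ with $X_u(f)$ sufficiently large.
\end{lemma}

\begin{proof}
The normalization of $R_u$ is finite. The minimal primes of $y_0$ in it give prime divisors $E\in X_u$ such that
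$X_u(f)=\min_EE(f)$ for $f\in\cA_u$. This proves the second assertion, and it shows that $a(X_u)\le\max_Ea(E)$.

Let $h_1$ be $h$ divided by its content. Then $R_u=O_u[y,z]/(h_1z-c)$ for some $c\in O_u$, so $\omega_{R_u/O_u}$ is
generated by $dy_{j+1}\cdots dy_r/h_1$. The canonical module of the normalization is contained in that of $R_u$. Hence
$A_P(E)\le A_{P_j}(u)+E(h_1)$, and Proposition \ref{formula} applies.
\end{proof}

In particular $a(X)<\infty$. So $\Psi$ extends continuously to a map from $\cB$ to the completion of $\cA$, and the
inequality defining $a(U)$ holds on $\cB$.

Let $w\in U$, and let $\mathcal E\subseteq\cA$ be a multiplicative set with $w(b)=U(b)<\infty$ for all
$b\in\mathcal E$. We call $U'=\{w'\in U\mid w'=w\text{ on }\mathcal E\}$ a \emph{face} of $U$.

\begin{lemma}\label{face}
Let $U\subseteq X$ be compact and nonempty.
\begin{enumerate}[\quad\rm(1)]
\item For a face $U'$ as above, $U'(f)=\sup_{b\in\mathcal E}(U(bf)-w(b))$ and $a(U')\le a(U)$.
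\item A bound $a\le c$ passes to the intersection of a decreasing directed family of nonempty compact sets.
\item For $f\in\cA$ there is $w\in U$ with $w(f)=U(f)$ and $a(w)\le a(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The inequality $\ge$ is clear. Let $\lambda<U'(f)$. The points $\alpha$ above $U$ with $\alpha(f)\le\lambda$ form
a compact set, and some $b\in\mathcal E$ has $\alpha(b)>w(b)$ on all of it. A high power of $b$ gives the inequality
$\le$. The bound on $a(U')$ follows because $\Psi(bf)=b\Psi(f)$.

(2) By compactness, $(\bigcap U_i)(f)=\sup U_i(f)$.

(3) Pass to the face on which $f$ takes its minimum. By (2) and Zorn's lemma it has a minimal nonempty compact subset
with $a\le a(U)$. By (1), every element of $\cA$ has constant value on this subset, so it is a point.
\end{proof}

\subsection{Enlarging and cutting}

\begin{lemma}\label{generation}
Consider a family of pairs $(x,\lambda_x)$, in which every $x\in\cB^\flat$ occurs with some weight
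$\lambda_x\ge X(x^\sharp)$. Let $Z$ be the set of points $\alpha$ of $\cB$ with $\alpha(x^\sharp)\ge\lambda_x$ for all
pairs, and assume $Z\ne\emptyset$. If $f\in\cB$ satisfies $\alpha(f)>\lambda$ on $Z$, then $f$ is a limit of sums of
monomials
$$\prod(x_i^{\nu_i})^\sharp,\qquad 0<\nu_i\in\zz[1/p],\qquad\sum\nu_i\lambda_{x_i}>\lambda.$$
\end{lemma}

\begin{proof}
For $x\in\cB^\flat$ let $\ell(x)$ be the supremum of all $\mu$ such that $x$ is a sum of monomials $\prod x_i^{\nu_i}$
of weight at least $\mu$. This defines a bounded ring seminorm. Since Frobenius is an automorphism,
$\ell(x^p)=p\ell(x)$. The spectral radius formula \cite[Theorem 1.3.1]{Be} gives $\ell(x)=\min_Z\alpha(x^\sharp)$. By
\eqref{sharp}, the lemma holds for $f=x^\sharp$. Repeated use of \eqref{approx} shows that a general $f$ is a limit of
sums of elements $x^\sharp$ with $\alpha(x^\sharp)>\lambda$ on $Z$.
\end{proof}

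Let $u$ be a divisor of level $j$, let $w\in X_u$ have $a(w)<\infty$, and let $0<\e<1$. Put
$$\ell_\e(f)=(1-\e)w(f)+\e X_u(f).$$
We define $U_\e=U_\e(w/u)$ to be the connected component of $w$ in
$$\{w'\in X_u\mid w'(f)\ge\ell_\e(f)\ \text{for all}\ f\in\cA_u\}.$$
The first part of the next result is an analogue of the convexity of log canonical thresholds in \cite{XZ}.

\begin{proposition}\label{enlarge}
Put $c=(1-\e)a(w)+\e a(X_u)$.
\begin{enumerate}[\quad\rm(1)]
\item The set $U_\e$ is convex in $X_u$, and $a(U_\e)\le c$.
\item If $f\in\cA_u$ has $U_\e(f)\ge0$ and $\lambda\ge0$, then there is $g\in\cA_u$ with
$$w(f-g)>\lambda\quad\text{and}\quad X_u(g)\ge\lambda-(\lambda+c+1)/\e.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $V$ be the set of $w'\in X$ with $w'\ge\ell_\e$ on $\cA$. Apply Lemma \ref{generation} with the weights
$\ell_\e(x^\sharp)$. By \eqref{approx} the set $Z$ lies above $V$. Hence every $f\in\cB$ with $V(f)>\mu$ is a limit of
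sums of elements with $\ell_\e>\mu$. The map $\Psi$ lowers $\ell_\e$ by at most $c$. This gives $a(V)\le c$. It also
shows that every $f\in\cA$ with $V(f)>\mu$ is a finite sum of elements of $\cA$ with $\ell_\e>\mu-c$, because
$\Psi f=f$.

(1) The set $V\cap X_u$ is convex in $X_u$, and it is the face of $V$ defined by $P_j\smallsetminus\{0\}$. Let $W$ be
an open and closed subset of it containing $w$. By Shilov's idempotent theorem \cite[\S7.4]{Be}, the characteristic
function of $W$ is a uniform limit of elements $e\in\cA_u$. So $W$ is a face of $V\cap X_u$ and is convex in $X_u$.
Since $U_\e$ is the intersection of these $W$, Lemma \ref{face} applies.

(2) Choose $W$ with $W(f)>-1$, and then $e$ with $(V\cap X_u)(ef)>-1$ and $w(f-ef)>\lambda$. By Lemma \ref{face}(1)
there is a nonzero $b\in P_j$ with $bef\in\cA$ and $V(bef)>u(b)-1$. Hence $ef=\sum f_i$ with $f_i\in\cA_u$ and
$\ell_\e(f_i)>-c-1$. Let $g$ be the sum of those $f_i$ with $w(f_i)\le\lambda$.
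\end{proof}

If $u$ has level $j-1$, restriction maps $X_u$ to the disc over $H(u)$ with coordinate $y_j$. The divisors of level $j$
above $u$ are the points $[\phi,\gamma]$ with $\gamma\in\qq$. Whenever we need $\phi\in\cA_u$, we replace $\phi$ by a
close approximation in $F_{j-1}[y_j]$. This does not affect its values below any given bound.

\begin{proposition}\label{cut}
Let $u$ have level $j-1$ and let $U$ be convex in $X_u$. Let $u'=[\phi,\gamma]$ be a divisor of level $j$ in the image
of $U$. Then $U\cap X_{u'}$ is convex in $X_{u'}$, and
$$a(U\cap X_{u'})\le a(U)+\gamma-U(\phi).$$
\end{proposition}

\begin{proof}
Convexity is clear. We first prove the following. Let $V$ be convex in $X$, let $f\in\cA$ and
$\kappa=\mu-V(f)\ge0$, and suppose that $V'=\{w\in V\mid w(f)\ge\mu\}$ is not empty. Then $a(V')\le a(V)+\kappa$.

By cutting in several steps we may assume $\kappa\le1/2$. By \eqref{approx} there is $z\in\cB^\flat$ with
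$z^\sharp=f+e$ and $V(e)\ge\mu$. Apply Lemma \ref{generation} to the pairs $(x,V(x^\sharp))$ and $(z,\mu)$; here $Z$
lies above $V'$. An element on which $V'(\cdot)$ exceeds $\lambda$ is then a limit of sums of terms
$g\,(z^\nu)^\sharp$ with $V(g)+\nu\mu>\lambda$. Write $\nu=n+\nu'$ with $n$ an integer and $0\le\nu'<1$, and expand
$(f+e)^n$. Since $V((z^{\nu'})^\sharp)\ge\nu'\mu-\kappa$, each term becomes a sum of elements $f^ig_i$ with
$V(g_i)+i\mu>\lambda-\kappa$. Now $\Psi(f^ig_i)=f^i\Psi(g_i)$ has value greater than $\lambda-\kappa-a(V)$ on $V'$.
This proves the assertion.

Apply it to $V=\{w\in X\mid w(g)\ge U(g)\text{ for all }g\in\cA\}$, which has $a(V)\le a(U)$ and $V\cap X_u=U$. Take
$f=b\phi\in\cA$ with $0\neq b\in P_{j-1}$, and $\mu=u(b)+\gamma$. Then $V'\cap X_u$ is a face of $V'$. Since $u'$ is
the least point of the disc with $w(\phi)\ge\gamma$, the set $U\cap X_{u'}$ is a face of $V'\cap X_u$. We conclude by
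Lemma \ref{face}.
\end{proof}

\section{Minimizing prime divisors}

Let $f_1,\dots,f_l$ be nonzero elements of $P$ which include $y_1,\dots,y_r$, and put $\tau(w)=(w(f_i))_i$. Let
$\chi\colon\rr^l\to\rr$ be continuous and piecewise affine, with finitely many pieces and rational coefficients. Let
$v$ be a point with $a(v)$ and $\tau(v)$ finite and with all $v(y_i)>0$. Let $\Omega$ be a neighborhood of $\tau(v)$.
We want to find a prime divisor $w$ with $\tau(w)\in\Omega$ at which $a+\chi\circ\tau$ is no larger than at $v$.

\subsection{Notation}

Put $h=\prod f_i$. Choose an integer $N>v(h)+1$ and a number $0<\beta<\min(1,v(y_1),\dots,v(y_r))$. On the resulting
space $X$ consider
$$\Phi(w)=a(w)+\chi(\tau(w))+M\operatorname{dist}(\tau(w),\Pi).$$
Here $\Pi$ is a small rational box containing $\tau(v)$, the distance is taken in the maximum norm, and $M$ is an
integer. Fix an integer $c_0>\Phi(v)$ and call $w\in X$ \emph{low} if $\Phi(w)<c_0$. Since $a\ge0$ and $\tau(X)$ is
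bounded, we can choose $M$ so large that every low point satisfies
$$\tau(w)\in\Omega,\qquad w(y_i)\ge\beta,\qquad w(h)\le N-1.$$
For a divisor $u$ of any level put
$$\Phi_*(u)=\min\bigl(c_0,\ \inf\{\Phi(w)\mid w\in X_u\}\bigr).$$
The letter $C$ will denote positive constants that depend only on these data. In particular they are independent of
the points, polynomials and numbers $\e$ chosen below. The terms $O(\cdot)$ and $o(\cdot)$ may depend on those choices.

Let $u$ have level $j-1$, let $w\in X_u$ be low, and put $U_\e=U_\e(w/u)$. Since $a(u)\le a(w)\le C$, the results
\ref{formula}, \ref{fiber} and \ref{enlarge} give $a(U_\e)\le a(w)+C\e$. The definition of $U_\e$, applied to $f_i$ and
$1/f_i$, gives $|w'(f_i)-w(f_i)|\le N\e$ for $w'\in U_\e$. Therefore
\begin{equation}\label{cost}
\Phi(w')-\Phi(w)\le a(w')-a(w)+C\e\quad\text{for all}\quad w'\in U_\e.
\end{equation}
By Proposition \ref{cut} and Lemma \ref{face}(3), every divisor $[\phi,\gamma']$ in the image of $U_\e$ satisfies
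\begin{equation}\label{move}
\Phi_*([\phi,\gamma'])\le\Phi(w)+C\e+\gamma'-U_\e(\phi).
\end{equation}
Note also that $U_\e(\phi)\ge(1-\e)w(\phi)$. We put $n=r-j+1$.

\begin{lemma}\label{width}
For $\lambda\ge1$ there is an $F_{j-1}$-subspace $W_\lambda\subseteq\cA_u$ of dimension at most
$C(\lambda/\e)^n+O(\lambda^{n-1})$ with the following property: for each $f\in\cA_u$ with $U_\e(f)\ge0$ there is
$g\in W_\lambda$ with $w(f-g)>\lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{fiber}, the element $g$ of Proposition \ref{enlarge}(2) is $y_0^{-L}$ times a polynomial over $O_u$ in
$y_j,\dots,y_r,y_0^N/h$, where $L=\lambda/\e-\lambda+O(1)$. These variables have value at least $\beta$ at $w$. So we
may omit the terms of degree greater than some $d=\lambda/(\beta\e)+O(1)$. What remains is $h^{-d}$ times a polynomial
of degree at most $d(1+\deg h)$ in $n$ variables.
\end{proof}

\begin{lemma}\label{dense}
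Let $w\in X_u$ be low, let $\phi\in O_{H(u)}[y_j]$ have $w(\phi)<\infty$, and let $\delta>0$. Then there is a divisor
$u'$ of level $j$ above $u$ with $\Phi_*(u')\le\Phi(w)+\delta$ and $|u'(\phi)-w(\phi)|\le\delta$.
\end{lemma}

\begin{proof}
Suppose that the image of $U_\e$ in the disc is a single point $u_1$. Every $f\in F_{j-1}[y_j]$ with $0\le u_1(f)<1$
then has the same initial form at $w$ as an element of $W_1$. So the graded ring of $u_1$ is finite over that of $u$.
Hence $H(u_1)$ is discretely valued and its residue field is finite over that of $u$. Proposition \ref{formula} for
$P_j$ gives $a(u_1)=\infty$, whereas $a(u_1)\le a(w)$.

Thus the image is compact, connected and not a point. Its least element has the form $[\psi,\mu]$ with
$\mu=U_\e(\psi)$, and the image contains $u'=[\psi,\mu']$ for all $\mu'>\mu$ close to $\mu$. The value of $[\psi,\mu]$
at $\phi$ lies between $(1-\e)w(\phi)$ and $w(\phi)$. Take $\e$ small and $\mu'$ rational and close to $\mu$, and use
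\eqref{move}.
\end{proof}

\subsection{The size of $U_\e$}

We shall prove the following statement by descending induction on $j$.

\smallskip
\noindent$(H_j)$ \emph{There is an integer $D>0$ with the following property. Above every divisor $u_j$ of level $j$
with $\Phi_*(u_j)<c_0$ there is a divisor $w\in X$ of level $r$, with restrictions $u_i$ to $P_i$, such that:}
\begin{enumerate}[\quad\rm(a)]
\item $\Phi(w)=\Phi_*(u_j)\in\frac1D\Gamma_{u_j}$.
\item \emph{For $i>j$ we can write $u_i=[\phi_i,\gamma_i]$, with $\phi_i$ minimal, so that
$$\Phi(w')\ge\Phi(w)+(\gamma_i-w'(\phi_i))/D$$
for all $w'\in X_{u_{i-1}}$ for which $\gamma_i-w'(\phi_i)$ is positive and sufficiently small.}
\end{enumerate}
The statement $(H_r)$ holds by Proposition \ref{formula}. Condition (b) keeps $U_\e$ small in the variables
$y_{j+1},\dots,y_r$. A dimension count then forces it to be large in the variable $y_j$.

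\begin{proposition}\label{speed}
Assume $(H_j)$. Let $u$ have level $j-1$, and let $u_j=[\phi,\gamma]$ be a divisor above it with $\Phi_*(u_j)<c_0$ and
$\phi$ minimal of degree $m$. Take $w$ as in $(H_j)$, and let $[\gamma-\e s,\gamma+\e t]$ be the set of values of
$\phi$ on $U_\e(w/u)$, where $t=\infty$ is allowed. Then
$$m\le C\min(s,t)(1+s)^{n-1}.$$
\end{proposition}

\begin{proof}
Fix $\sigma>\min(s,t)$. Put $\psi=\phi$ if $s\le t$, and $\psi=\phi^{-1}$ otherwise. In the second case $\psi$ exists
in the completion of $\cA_u$ with respect to any convex set on which $\phi$ has finite values, and we approximate it by
elements of $\cA_u$ when necessary.

\smallskip\noindent\emph{Step 1.} For all small $\e'>0$, the set $U=U_{\e'}(w/u)$ satisfies
$$U(\phi)\ge\gamma-(s+1)\e'\quad\text{and}\quad U(\psi)\ge w(\psi)-\sigma\e'.$$
To see this, apply Proposition \ref{enlarge}(2) to $f=y_0^{-\lfloor d(\gamma-\e s)\rfloor}\phi^d$ with $\lambda=w(f)$.
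After rescaling we obtain $g$ with $w(\phi^d-g)>d\gamma$ and $X_u(g)\ge d\gamma-ds-O(1)$, where $O(1)$ does not depend
on $d$. For small $\e'$ we have $\ell_{\e'}(\phi^d-g)>d\gamma$, and hence
$U(\phi)\ge\gamma-\e'(s+O(1/d))$. If $t<s$, the same argument applies to an approximation $\psi_1\in\cA_u$ of
$\phi^{-1}$ on $U_\e$, and $\ell_{\e'}(\psi_1\phi-1)>0$ for small $\e'$. Now take $d$ large.

\smallskip\noindent\emph{Step 2.} For small $\e'$ there is $K\le C(1+s)$, $K\ge1$, with
$$(U\cap X_{u_{i-1}})(\phi_i)\ge\gamma_i-K\e'\quad\text{for all}\quad i>j.$$
By Step 1 and Proposition \ref{cut}, $a(U\cap X_{u_j})\le a(w)+C(1+s)\e'$. Suppose that such a bound holds for
$U\cap X_{u_{i-1}}$. By Lemma \ref{face}(3) and \eqref{cost}, the minimum of $\phi_i$ on this set is attained at some
$w'$ with $\Phi(w')\le\Phi(w)+C(1+s)\e'$. Since $0\le\gamma_i-w'(\phi_i)\le\e'\gamma_i$, condition (b) gives
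$\gamma_i-w'(\phi_i)\le DC(1+s)\e'$. Proposition \ref{cut} then gives a bound of the same form for $U\cap X_{u_i}$.
We now fix $\e'$.

\smallskip\noindent\emph{Step 3.} Finite-dimensional $H(u_i)$-subspaces of $H(w)$ have orthogonal bases, so $w$
induces valuations on their exterior powers. The value of $g_1\wedge\dots\wedge g_b$ is the sum over $e$ of the largest
value of $g_e$ modulo the span of $g_1,\dots,g_{e-1}$. Let $\delta_i(b)$ be $1/b$ times the infimum of this value over
all $g_1,\dots,g_b\in\cA_u$ with $U(g_e)\ge0$. Here $j-1\le i\le r$ and $u_{j-1}=u$. We have $\delta_r(1)=0$, and we
claim that, uniformly in $b$:
\begin{align*}
\delta_{i-1}(db)&\le\delta_i(b)+K\e'd+o(d)\qquad(i>j),\\
\delta_{j-1}(mdb)&\le\delta_j(b)+\sigma\e'd+O(1).
\end{align*}

For the first inequality, consider the elements $\phi_i^\nu g_e$ with $0\le\nu<d$, ordered first by $e$. By
\eqref{expansion}, the value of their exterior product over $H(u_{i-1})$ is at most $b\sum_\nu\nu\gamma_i$ plus $d$
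times the value of $\bigwedge g_e$ over $H(u_i)$. The tensor product seminorm on $\cA_{u_{i-1}}$ formed from $u_{i-1}$
and $U(\cdot)$ has spectrum $U\cap X_{u_{i-1}}$. By Step 2 and the spectral radius formula, $\phi_i^\nu$ is therefore a
sum of products $cg$ with $c\in F_{i-1}$, $g\in\cA_u$ and
$$U(g)\ge0,\qquad u_{i-1}(c)\ge\nu\gamma_i-K\e'd-o(d).$$
Expand the exterior product accordingly. A term of least value gives the first inequality.

For the second, replace the $\phi_i^\nu$ by the products of $\psi^\nu$ with an orthogonal basis of the polynomials in
$y_j$ of degree less than $m$. These $md$ elements of $H(u_j)$ are orthogonal over $H(u)$ by \eqref{expansion}. Use
Step 1 in place of Step 2.

\smallskip\noindent\emph{Step 4.} For large $x$, use the first inequality with $d=\lfloor x/K\rfloor$ and the second
with $d=\lfloor x/\sigma\rfloor$. We find $b\sim mx^n/(\sigma K^{n-1})$ with $\delta_{j-1}(b)\le n\e'x+o(x)$.

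On the other hand, suppose that $\dim W_\lambda\le b/2$ in Lemma \ref{width} for $U$. Write each $g_e$ as an element of
$W_\lambda$ plus an error of value greater than $\lambda$. Every nonzero term of the expanded product $\bigwedge g_e$
has at least $b/2$ error factors, so $\delta_{j-1}(b)\ge\lambda/2$. For $\lambda=3n\e'x$ this is impossible. Hence
$b<2\dim W_\lambda\le Cx^n+o(x^n)$, which gives $m\le C\sigma K^{n-1}$.
\end{proof}

\subsection{The induction}

The use of integrality in Step 2 below is modeled on Kedlaya's treatment of convex functions in \cite{Ke}.

\begin{proposition}\label{induction}
For $j\ge1$, the statement $(H_j)$ implies $(H_{j-1})$.
\end{proposition}

\begin{proof}
Let $u$ have level $j-1$, with $\Phi_*(u)<c_0$. For a monic irreducible $\phi\in O_{H(u)}[y_j]$ of degree $m$, put
$g(\gamma)=\Phi_*([\phi,\gamma])$ for rational $\gamma\ge\gamma_\phi$. All constants below are independent of $u$.

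\smallskip\noindent\emph{Step 1. The function $g$ is Lipschitz on $(\gamma_\phi,\infty)$, with a constant $K_m$ that
depends only on $m$, and $g(\gamma_\phi)\le\lim_{\gamma\downarrow\gamma_\phi}g(\gamma)$.}

Let $\gamma>\gamma_\phi$ with $g(\gamma)<c_0$. Then $A_{P_j}([\phi,\gamma])\le C$, so \ref{general}(b) for $O_u[y_j]$
gives $\gamma\le Cm$. In Proposition \ref{speed} we have $s\le\gamma$. Hence $s,t\ge\sigma_m$ for all $\e$, where
$\sigma_m>0$ depends only on $m$. Let $\gamma'$ be rational with $0<|\gamma'-\gamma|<\sigma_m$, and put
$\e=|\gamma'-\gamma|/\sigma_m$. The image of $U_\e$ is connected, so it contains $[\phi,\gamma']$. Now \eqref{move}
gives
$$g(\gamma')\le g(\gamma)+K_m|\gamma'-\gamma|.$$
This is trivially true when $g(\gamma)=c_0$. We extend $g$ continuously to $(\gamma_\phi,\infty)$.

\smallskip\noindent\emph{Step 2. On $(\gamma_\phi,\infty)$ the function $g$ is piecewise affine. Its slopes lie in
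$\frac1D\zz$ and its break points lie in $\frac1{L_m}\Gamma_u$, for an integer $L_m$ that depends only on $m$.}

Let $\zz\rho$ be the value group of the extension of $H(u)$ defined by $\phi$. It is contained in
$\frac1{m!}\Gamma_u$. By \ref{disc} and condition (a), we have $g(\rho b/d)\in\frac{\rho}{Dd}\zz$ for integers $b,d$.
Every reduced fraction $b/d$ has arbitrarily close neighbors $b'/d'$ with $bd'-b'd=\pm1$. The chord of $g$ through the
two corresponding points has the form $(e\gamma+e'\rho)/D$ with $e,e'\in\zz$, and $|e|\le DK_m$ by Step 1. So the graph
of $g$ lies in the union of this locally finite family of lines. Two distinct lines of the family can meet only over a
group of the form $\frac1{L_m}\Gamma_u$. The assertion follows by continuity.

\smallskip\noindent\emph{Step 3. There is $m_0\geq1$ such that $g$ is nondecreasing on $[\gamma_\phi,\infty)$ whenever
$m>m_0$.}

Let $\gamma>\gamma_\phi$ be rational with $g(\gamma)<c_0$. Proposition \ref{speed} gives $s\ge s_m$ for all $\e$, where
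$s_m\to\infty$ as $m\to\infty$. Take $\gamma'$ slightly larger than $\gamma-\e s$ in \eqref{move}. Then
$$g(\gamma')\le g(\gamma)+2C\e\quad\text{and}\quad\e s_m/2\le\gamma-\gamma'\le\e\gamma.$$
Letting $\e\to0$ shows that the left slope at $\gamma$ is at least $-4C/s_m$. For large $m$ this exceeds $-1/D$, so the
slope is nonnegative by Step 2.

\smallskip\noindent\emph{Step 4. The minimum.}

By Lemma \ref{dense}, $\Phi_*(u)$ is the infimum of $\Phi_*$ over the divisors of level $j$ above $u$. Start with such
a divisor $[\phi,\gamma]$, where $\phi$ is minimal. If $m>m_0$, we can pass to $[\phi,\gamma_\phi]$ without increasing
$\Phi_*$. If $m\le m_0$, we can pass either to $[\phi,\gamma_\phi]$ or to a point with
$\gamma\in\frac1{L_m}\Gamma_u$. The point $[\phi,\gamma_\phi]$ has smaller degree, or else it is $[y_j,0]$. So after
finitely many steps we reach a divisor with value group in $\frac1L\Gamma_u$, where $L$ is independent of $u$. On these
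divisors $\Phi_*$ is bounded below and takes values in the discrete group $\frac1{DL}\Gamma_u$. Hence the infimum is
attained and lies in this group.

Choose a minimizing divisor $u_j=[\phi,\gamma]$ of least degree, with $\phi$ minimal. By Step 1, the minimizing values
of $\gamma$ do not accumulate at $\gamma_\phi$; note here that $\Phi_*([y_j,0])=c_0$. So we may take $\gamma$ least.
Then $\gamma$ is a break point, and the left slope there is at most $-1/D$. Let $w$ be given by $(H_j)$ for $u_j$.

\smallskip\noindent\emph{Step 5. Condition {\rm(b)} for $i=j$.}

Choose $\delta>0$ such that $g$ is affine on $[\gamma-\delta,\gamma]$ and $(\gamma-\delta,\gamma)$ does not meet
$\frac1{m_0!}\Gamma_u$. Let $u'$ be a divisor of level $j$ above $u$ with
$\gamma'=u'(\phi)\in(\gamma-\delta,\gamma)$. Each point strictly beyond $[\phi,\gamma']$ on the path to $u'$ is given
by a closed disc on which $\phi$ has constant value $\gamma'$. Its degree therefore exceeds $m_0$. By Step 3,
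$$\Phi_*(u')\ge g(\gamma')\ge\Phi(w)+(\gamma-\gamma')/D.$$
Lemma \ref{dense} gives the same lower bound for $\Phi(w')$, whenever $w'\in X_u$ is low and
$\gamma'=w'(\phi)\in(\gamma-\delta,\gamma)$. If $w'$ is not low, then $\Phi(w')\ge c_0\ge g(\gamma')$. Thus $(H_{j-1})$
holds with the integer $DL$.
\end{proof}

The statement $(H_0)$ provides a prime divisor $w$ with $\Phi(w)\le\Phi(v)$. This proves:

\begin{theorem}\label{minimum}
With $\tau$, $\chi$, $v$ and $\Omega$ as at the beginning of this section, there is a prime divisor $w$ over $P$ with
$w(y_0)=1$, $\tau(w)\in\Omega$, and
$$a(w)+\chi(\tau(w))\le a(v)+\chi(\tau(v)).$$
\end{theorem}

\section{Localization of multiplier modules}

In this section $R$ is an excellent normal domain with a dualizing complex and fraction field $K$.

\subsection{A determinant}

Let $O$ be a valuation ring and let $L$ be a complex of finite free $O$-modules in homological degrees $\ge0$. Let
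$\overline L_1$ be the cokernel of $L_2\to L_1$ modulo torsion. Put
$$\Delta(L)=\det L_0\otimes(\det\overline L_1)^{-1}=\det H_0(L)\otimes\det(H_1(L)/\text{torsion})^{-1}.$$
This is a lattice in a line over $\Frac O$, and it is compatible with injections of valuation rings. We use it as a
substitute for the Nash ideal of \cite{dFD}, since $R$ need not have a finite module of differentials.

\begin{lemma}\label{det}
Let $L'\to L\to L''$ be an exact triangle of such complexes.
\begin{enumerate}[\quad\rm(1)]
\item If $L''$ is concentrated in degrees $0$ and $1$, then $\Delta(L)=\Delta(L')\otimes\det L''$.
\item If $L'$ has torsion homology, then $\Delta(L)\supseteq\Delta(L'')$ and $\Delta(L')\supseteq O$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $H_2(L'')=0$, and $H_1(L'')$ is torsion-free. So $H_1(L')$ and $H_1(L)$ have the same torsion, and the
homology sequence gives the formula. In (2) the map $H_0(L)\to H_0(L'')$ is surjective with torsion kernel, and the map
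on $H_1$ modulo torsion is an inclusion of lattices. The determinant of a torsion module contains $O$.
\end{proof}

\subsection{Limits of prime divisors}

Let $(E_i)$ be a family of prime divisors over $R$, and fix an ultrafilter on the index set. Limits and the words ``for
most $i$'' refer to this ultrafilter. Then $v=\lim E_i$ is a semivaluation on $R$. Let $\q=\{v>0\}$ be its center and
let $S$ be the completion of $R_\q$. The semivaluation $v$ extends continuously to $S$.

Suppose that $S$ is finite and generically \'etale over a complete regular local ring $Q$, and let $\theta\in\omega_S$
be the image of a generator of $\omega_Q$. Let $c_1,\dots,c_m\in Q\cap R_\q$ and $q\ge1$ be such that
$Q'=Q[T_1,\dots,T_m]/(T_e^q-c_e)$ is a regular local ring. Let $\Theta$ denote the coefficient of $\prod T_e^{q-1}$.

\begin{proposition}\label{limit}
Let $\eta\in\omega_K$, and assume $\eta=(g_1/g_2)\theta$ with $g_1,g_2\in S$ of finite value. For every $f\in Q'$ with
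$v(\Theta f)<\infty$ we have:
$$\lim A(\eta;E_i)\ge v(g_1)-v(g_2)+v(f)-v(\Theta f).$$
\end{proposition}

\begin{proof}
Choose a finite free $R$-algebra $R'$ with $R'_\q=R_\q[T]/(T_e^q-c_e)$. The ring $S'=R'\otimes_RS=S\otimes_QQ'$ is
finite and generically \'etale over $Q'$, so $R'$ is reduced. Put $\xi=\eta\Theta$, and let $E_i'$ be an extension of
$E_i$ with $A(\xi;E_i')$ least. By Lemma \ref{trace}, applied to approximations of $f$ in $R'_\q$, it suffices to show
that
\begin{equation}\label{goal}
\lim A(\xi;E_i')\ge v(g_1)-v(g_2).
\end{equation}

Most $E_i'$ are valuations on the same factor $K'$ of $R'\otimes K$. The elements with $E_i'\ge0$ for most $i$ form a
valuation ring of $K'$. By Gabber's theorem \cite[Exp.~VII, 1.1]{ILO}, a quasi-excellent scheme has a covering by
regular schemes for the alteration topology. Hence this valuation ring has an extension $V$ to a finite extension $K''$
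of $K'$, such that $V$ contains a regular finitely generated $R'$-algebra $W$ with fraction field $K''$. We may assume
that $\omega_W$ is free. Extend the $E_i'$ to a normal closure of $K''$, and conjugate all of them by one suitable
automorphism. This gives extensions $E_i''$ to $K''$ such that $V$ consists of the elements with $E_i''\ge0$ for most
$i$.

A homomorphism essentially of finite type between regular rings is a local complete intersection. Its relative
dualizing module is the determinant of its cotangent complex, compatibly with composition. In particular
$\omega_{K''}=\omega_{K'}\otimes\det L_{K''/K'}$. So for each valuation ring $O\supseteq W$ of $K''$ we obtain a
lattice
$$\cN(O)=\omega_W\otimes\Delta(L_{W/R'}\otimes O)^{-1}\subseteq\omega_{K'}\otimes K''.$$
Write $\xi$ as $b$ times a generator of $\cN(V)$, where $b\in K''$. The generator is determined by finitely many
divisibilities among minors. So it also generates $\cN(O_{E_i''})$ for most $i$.

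For such an $i$ put $O'=O_{E_i'}$ and $O''=O_{E_i''}$. Apply Lemma \ref{det} to the factorizations $R'\to W\to O''$ and
$R'\to O'\to O''$. This gives
$$\Delta(L_{W/R'}\otimes O'')\otimes\omega_{O''/W}=\Delta(L_{O'/R'}\otimes O'')\otimes\omega_{O''/O'}
\supseteq\omega_{O''/O'}.$$
Thus $\cN(O'')\subseteq\omega_{O'}\otimes O''$, and so $A(\xi;E_i')\ge E_i''(b)$.

Now let $O\supseteq V$ be the valuation ring of the elements with $\lim E_i''\ge0$. It dominates $R_\q$. Since
$O\otimes_RS$ is faithfully flat over $O$, there is a valuation ring $\widehat O$ which dominates $O$ and is birational
to a component of $O\otimes_RS$. The ring $\widehat W=W\otimes_RS$ is regular, because $R$ is excellent. Lemma
\ref{det}(2) for $Q'\to S'\to\widehat W$, together with flat base change, gives
$$\omega_{\widehat W/Q'}\otimes\widehat O\supseteq\Delta(L_{W/R'}\otimes\widehat O).$$
Hence $\cN(O)\otimes\widehat O$ contains the image $\theta\Theta$ of a generator of $\omega_{Q'}$. In other words,
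$bg_2/g_1\in\widehat O$. The elements $g_1,g_2$ have finite value, so they differ by units of $\widehat O$ from all
sufficiently close elements of $R_\q$. Therefore $\lim E_i''(b)\ge v(g_1)-v(g_2)$, which proves \eqref{goal}.
\end{proof}

\subsection{The localization theorem}

Let $\fa=\prod\fa_e^{\lambda_e}$ be a finite formal product of nonzero ideals, with rational exponents of either sign.
Put $E(\fa)=\sum\lambda_eE(\fa_e)$. The \emph{multiplier module} is
$$J(R,\fa)=\{\eta\in\omega_K\mid A(\eta;E)>E(\fa)\ \text{for all prime divisors $E$ over $R$}\}.$$

\begin{theorem}\label{localization}
For every $\p\in\Spec(R)$ we have $J(R,\fa)_\p=J(R_\p,\fa)$.
\end{theorem}

\begin{proof}
The inclusion $\subseteq$ is clear. Suppose that $\eta\in J(R_\p,\fa)$ is not in $J(R,\fa)_\p$. Then for each
$s\in R\smallsetminus\p$ there is a prime divisor $E_s$ with
\begin{equation}\label{bad}
A(\eta;E_s)+E_s(s)\le E_s(\fa).
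\end{equation}
Choose $t\ne0$ such that $R_t$ is regular, $\eta$ generates $\omega_{R_t}$, and all $\fa_eR_t=R_t$. Then $E_s(t)>0$,
and we normalize $E_s(t)=1$. The numbers $E_s(\fa)$ are now bounded.

Take an ultrafilter on $R\smallsetminus\p$ which contains the set of multiples of each element, and define $v$, $\q$
and $S$ as above. If $\q$ contains a prime number $p$ which is nonzero in $R$, we may assume $v(p)<\infty$. Indeed,
otherwise we replace $t$ by $pt$ and normalize again, after which $v(p)=1$.

\smallskip\noindent\emph{Claim.} We have $\lim A(\eta;E_s)>-\infty$, and there is a prime divisor $E$ over $R_\q$ with
$A(\eta;E)\le E(\fa)$.

\smallskip
Granting the claim, \eqref{bad} shows that $\lim E_s(s)$ is finite. For $b\notin\p$, each power of $b$ divides most
$s$, so $v(b)=0$. Hence $\q\subseteq\p$, and the existence of $E$ contradicts $\eta\in J(R_\p,\fa)$. It remains to
prove the claim.

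\smallskip\noindent\emph{Case 1: $R_\q$ contains $\qq$.} By \cite{T1} there is a normal blow-up of $\Spec(R)$ with the
following properties over $R_\q$: it is regular, it is an isomorphism where $t\neq0$, the $\fa_e$ become invertible, and
the divisor of $t$ has strict normal crossings support. Most $E_s$ are centered on one affine chart. At the center of
their limit on this chart, let $x_1,\dots,x_m$ be the regular parameters that divide $t$, and let $D_e=\ord_{x_e}$.
Apply Proposition \ref{limit} to the chart, with $Q=S$, $c_e=x_e$ and $f=\prod T_e^{q-1}$, and let $q\to\infty$. We get
$$\sum v(x_e)A(\eta;D_e)\le\lim A(\eta;E_s)\le\lim E_s(\fa)=\sum v(x_e)D_e(\fa).$$
The $v(x_e)$ are positive and finite, so one of the $D_e$ is the required divisor.

\smallskip\noindent\emph{Case 2: $R_\q$ has residue characteristic $p$.} The prime $\n=\{v=\infty\}$ of $S$ does not
contain $t$, so $S_\n$ is regular. Take $Q=\Lambda[[y_1,\dots,y_r]]$, $\zeta$ and $G$ from Lemma \ref{normalization},
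and rescale so that $v(y_0)=1$. Both $\eta$ and $\theta$ generate $\omega_S$ at $\n$. Thus $\eta=(g_1/g_2)\theta$ with
$g_1,g_2\notin\n$. Choose generators $g_i\notin\n$ of $\fa_e$, indexed by disjoint sets $I_e$ of integers $\geq 3$.
Put $G_0=G'$. Since $G'(\zeta)S\subseteq Q[\zeta]$, we can write $g_i=G_i(\zeta)/G_0(\zeta)$ with $G_i\in Q[z]$.

We first thicken $v$ to a point of a polydisc. Choose $d$ such that $\rho=v(t^d)$ exceeds all $v(G_i(\zeta))$, and
choose $\zeta_0\in\q R_\q$ with $v(\zeta-\zeta_0)>\rho$. Let $\widetilde E_s$ be the prime divisor over $R[x]$ which is
the Gauss extension of $E_s$ in the variable $x/t^d$. Then
$$A(\eta\,dx;\widetilde E_s)=A(\eta;E_s)+\rho.$$
Let $\widetilde v$ be the limit of the $\widetilde E_s$, and embed $Q[[z]]$ in $S[[x]]$ by $z=\zeta_0+x$. We have
$\widetilde v(G_i)=v(G_i(\zeta))$ and $\widetilde v(G)=\widetilde v(G_0)+\rho$.

Write $y_{r+1}=z$ and $P=\Lambda[y_1,\dots,y_{r+1}]$. For a semivaluation $w$ on $Q[z]$ with finite values at $G$ and
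the $G_i$, put $\rho(w)=w(G)-w(G_0)$ and
$$\chi_0(w)=w(G_1)-w(G_2)-\rho(w)-\sum_e\lambda_e\min_{i\in I_e}\bigl(w(G_i)-w(G_0)\bigr).$$
Apply Proposition \ref{limit} to $R[x]$ and $Q[[z]]$, where the $c_e$ are $y_0,\dots,y_{r+1}$ and finitely many
elements of $B$. Use $\Psi(f)=\Theta(f\prod T_e^{q-1})$, and let $q$ run through the powers of $p$. This gives
$$a(\widetilde v)+\sum_{i=0}^{r+1}\widetilde v(y_i)+\chi_0(\widetilde v)\le\lim\bigl(A(\eta;E_s)-E_s(\fa)\bigr)\le0.$$
Since $a(\widetilde v)\ge0$, the first part of the claim follows.

On semivaluations whose values at the $y_i$, $G$ and $G_i$ are close to those of $\widetilde v$, we may replace $G$ and
the $G_i$ by polynomial truncations without changing their values. So Theorem \ref{minimum}, Proposition \ref{formula}
and \ref{general}(c) provide a prime divisor $w$ over $Q[z]$, centered at $(y_0,\dots,y_{r+1})$, with
$$A_{Q[z]}(w)+\chi_0(w)\le0\quad\text{and}\quad\rho(w)>w(G_i)\ \text{for all $i$}.$$

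We now return to $S$. Since $w(G)>2w(G')$, Hensel's lemma gives a root $\zeta'$ of $G$ in $H(w)$ with
$w(z-\zeta')=\rho(w)$. Sending $\zeta$ to $\zeta'$ embeds $S[z]$ in $H(w)$. Let $w_1$ be the induced valuation on
$S[z]$, and let $E$ be its restriction to $S$. The valuation $E$ is centered at the maximal ideal, and its residue
field has transcendence degree at least $r$ over that of $S$. So $E$ is a prime divisor. Moreover
$E(g_i)=w(G_i)-w(G_0)$.

The valuations $w_1$ and $w$ have the same completion, so $A(\theta\,dz;w_1)=A_{Q[z]}(w)$. Apply \ref{general}(a) to
$O_E[z]$ with the parameters $\pi_E$ and $z-\zeta$. This gives $A(\theta\,dz;w_1)\ge A(\theta;E)+\rho(w)$. Therefore
$$A(\eta;E)-E(\fa)\le A_{Q[z]}(w)+\chi_0(w)\le0.$$
By \ref{general}(c), $E$ restricts to the required prime divisor over $R_\q$.
\end{proof}

\begin{corollary}\label{finite}
There is a normal blow-up $Y\to\Spec(R)$ such that the prime divisors on $Y$ suffice in the definition of $J(R,\fa)$.
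\end{corollary}

\begin{proof}
For a normal blow-up $Y$, let $J_Y\supseteq J=J(R,\fa)$ be the finitely generated module defined by the divisors on
$Y$. Choose $Y$ such that the support of $J_Y/J$ is minimal, and suppose that $\p$ is a minimal prime of this support.
The module $(J_Y/J)_\p$ has finite length. Every prime divisor appears on some normal blow-up $Y'$ that dominates $Y$.
So by Theorem \ref{localization}, the directed family of submodules $(J_{Y'}/J)_\p$ has zero intersection. One of them
is therefore zero, contrary to the choice of $Y$.
\end{proof}

\section{Openness of the pseudo-rational locus}

Let $R$ be an excellent normal Cohen-Macaulay local ring with a dualizing complex. By duality \cite[\S4]{LT}, the
injectivity condition for $Y$ in the definition of pseudo-rationality says that $\Gamma(Y,\omega_Y)=\omega_R$. Thus $R$
is pseudo-rational if and only if $J(R)=\omega_R$, where $J(R)$ is the multiplier module of the unit ideal. An
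excellent ring need not have a dualizing complex, so we pass to an \'etale neighborhood.

\begin{slemma}\label{etale}
Let $R\to R_1$ be an essentially \'etale local homomorphism of excellent local rings. If $R_1$ is pseudo-rational, then
so is $R$. The converse holds if $R_1$ has a dualizing complex.
\end{slemma}

\begin{proof}
Normality and the Cohen-Macaulay property ascend and descend. By flat base change, the injectivity condition holds for
$Y$ if and only if it holds for $Y\otimes_RR_1$. This gives the first assertion. A prime divisor $E_1$ over $R_1$
restricts to a prime divisor $E$ over $R$, and $O_{E_1}$ is a localization of $O_E\otimes_RR_1$. So $E_1$ appears on
some $Y\otimes_RR_1$. If $R$ is pseudo-rational, it follows that $J(R_1)=\omega_{R_1}$.
\end{proof}

\begin{stheorem}\label{main}
Let $R$ be an excellent ring. Then the set
$$U_{PR}(R)=\{\p\in\Spec(R)\mid R_\p\ \text{is pseudo-rational}\}$$
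is open in $\Spec(R)$.
\end{stheorem}

\begin{proof}
Let $\p\in U_{PR}(R)$. The henselization of $R_\p$ is excellent and Cohen-Macaulay. It has the approximation property
by Popescu's theorem, and hence it has a canonical module, by \cite{Hi} or \cite{Ro}. This module comes from a finitely
generated module $\omega$ over an \'etale neighborhood $(R_1,\p_1)$ of $\p$. The trivial extension $R_1\ltimes\omega$
is Gorenstein at $\p_1$. The Gorenstein, Cohen-Macaulay and normal loci of excellent rings are open
\cite[\S24]{Ma}, \cite[(7.8.3)]{Gr}. After shrinking, we may therefore assume that $R_1$ is a normal Cohen-Macaulay
domain and a homomorphic image of a Gorenstein ring.

By Theorem \ref{localization}, $U_{PR}(R_1)$ is the complement of the support of $\omega_{R_1}/J(R_1)$, so it is open.
By Lemma \ref{etale} it contains $\p_1$, and its image lies in $U_{PR}(R)$. This image is an open neighborhood of $\p$.
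\end{proof}

\section{Applications}

Let $R$ be an excellent normal domain with a dualizing complex, and let $\Delta$ be a $\qq$-divisor such that
$K_R+\Delta$ is $\qq$-Cartier. Let $A_\Delta(E)$ denote the log discrepancy of $E$ for the pair $(R,\Delta)$. For $\fa$
as in Section 4, the multiplier ideal is
$$\mathcal J(R,\Delta,\fa)=\{g\in K\mid E(g)+A_\Delta(E)>E(\fa)\ \text{for all prime divisors $E$}\}.$$
The triple is Kawamata log terminal if $1$ belongs to it.

\begin{scorollary}
The ideal $\mathcal J(R,\Delta,\fa)$ commutes with localization and is computed on one normal blow-up. In particular,
the Kawamata log terminal locus of $(R,\Delta,\fa)$ is open in $\Spec(R)$.
\end{scorollary}

\begin{proof}
Let $K_R$ be the divisor of $\eta\in\omega_K$. Write the invertible fractional ideal of a multiple $m(K_R+\Delta)$ as
$b^{-1}\fb$, with $b\in R$ and $\fb\subseteq R$. Then $A_\Delta(E)=A(\eta;E)-(E(\fb)-E(b))/m$. Hence
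$\mathcal J(R,\Delta,\fa)\eta=J(R,\fa\,\fb^{1/m}(b)^{-1/m})$, and Theorem \ref{localization} and Corollary
\ref{finite} apply.
\end{proof}

For $R$ regular and $\Delta=0$, the multiplier ideal of an ideal $I$ is Lipman's adjoint $\widetilde I$ \cite{Li}.

\begin{scorollary}
Let $I$ be a nonzero ideal of an excellent regular domain $R$. Then $\widetilde{IR_\p}=\widetilde IR_\p$ for all
$\p\in\Spec(R)$, and finitely many prime divisors suffice to define $\widetilde I$.\qed
\end{scorollary}

We end with the counterpart of Theorem \ref{main} for loci in the base ring of a graded ring, the setting of \cite{RS}.

\begin{scorollary}
Let $A=\bigoplus_{i\ge0}A_i$ be an excellent graded ring. Then the set
$$U^0_{PR}(A)=\{\p\in\Spec(A_0)\mid\text{all local rings of $A\otimes_{A_0}(A_0)_\p$ are pseudo-rational}\}$$
is open in $\Spec(A_0)$.
\end{scorollary}

\begin{proof}
We first show that $U_{PR}(A[x])$ is the preimage of $U_{PR}(A)$. If $A[x]$ is pseudo-rational at a prime above $\q$,
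then it is so at $\q A[x]$ by Theorem \ref{main}. Hence $A_\q$ is pseudo-rational by flat base change. For the converse,
Lemma \ref{etale} allows us to assume that $A$ is a pseudo-rational local ring with a dualizing complex. A prime divisor
over $A[x]$ restricts to a prime divisor or to the trivial valuation; let $O$ be the valuation ring of the restriction.
Then $O[x]$ is regular and $\omega_A\,dx\subseteq\omega_{O[x]}$. So $J(A[x])=\omega_{A[x]}$.

By Theorem \ref{main}, the complement of $U_{PR}(A)$ is defined by a radical ideal $\fb$. By the above,
$\fb[x,x^{-1}]$ is stable under the automorphism of $A[x,x^{-1}]$ that multiplies $A_i$ by $x^i$. Thus $\fb$ is graded,
and $U^0_{PR}(A)$ is the complement of $V(\fb\cap A_0)$.
\end{proof}

\begin{thebibliography}{BMP}

\bibitem[APZ]{APZ} V.~Alexandru, N.~Popescu, A.~Zaharescu, \emph{A theorem of characterization of residual
transcendental extensions of a valuation}, J. Math. Kyoto Univ. \textbf{28} (1988).

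\bibitem[Be]{Be} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math.
Soc., 1990.

\bibitem[BMP]{BMP} B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, J.~Witaszek, \emph{Test ideals in
mixed characteristic: a unified theory up to perturbation}, arXiv:2401.00615.

\bibitem[BST]{BST} M.~Blickle, K.~Schwede, K.~Tucker, \emph{$F$-singularities via alterations}, Amer. J. Math.
\textbf{137} (2015).

\bibitem[Ca]{Ca} E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002.

\bibitem[CP]{CP} V.~Cossart, O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra
\textbf{529} (2019).

\bibitem[DT]{DT} R.~Datta, K.~Tucker, \emph{Openness of splinter loci in prime characteristic}, arXiv:2103.10525.

\bibitem[dFD]{dFD} T.~de Fernex, R.~Docampo, \emph{Jacobian discrepancies and rational singularities}, J. Eur. Math.
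Soc. \textbf{16} (2014).

\bibitem[Fa]{Fa} G.~Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem[Gr]{Gr} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV}, Publ. Math. IH\'ES \textbf{24}
(1965), \textbf{32} (1967).

\bibitem[Hi]{Hi} V.~Hinich, \emph{Rings with approximation property admit a dualizing complex}, Math. Nachr.
\textbf{163} (1993).

\bibitem[ILO]{ILO} L.~Illusie, Y.~Laszlo, F.~Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la
cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque \textbf{363--364} (2014).

\bibitem[JM]{JM} M.~Jonsson, M.~Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals},
Ann. Inst. Fourier \textbf{62} (2012).

\bibitem[Ke]{Ke} K.~Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals, III}, Compos. Math.
\textbf{145} (2009).

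\bibitem[Li]{Li} J.~Lipman, \emph{Adjoints of ideals in regular local rings}, Math. Res. Lett. \textbf{1} (1994).

\bibitem[LT]{LT} J.~Lipman, B.~Teissier, \emph{Pseudo-rational local rings and a theorem of Brian\c con-Skoda about
integral closures of ideals}, Michigan Math. J. \textbf{28} (1981).

\bibitem[Ly]{Ly} S.~Lyu, \emph{On some properties of birational derived splinters}, arXiv:2210.03193.

\bibitem[Ma]{Ma} H.~Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1986.

\bibitem[Ro]{Ro} C.~Rotthaus, \emph{Descent of the canonical module in rings with the approximation property}, Proc.
Amer. Math. Soc. \textbf{124} (1996).

\bibitem[RS]{RS} C.~Rotthaus, L.~M.~\c Sega, \emph{Open loci of graded modules}, arXiv:math/0403399.

\bibitem[Sc]{Sc} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES \textbf{116} (2012).

\bibitem[T1]{T1} M.~Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math.
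\textbf{219} (2008).

\bibitem[T2]{T2} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces},
arXiv:1410.3079.

\bibitem[Ve]{Ve} J.~V\'elez, \emph{Openness of the F-rational locus and smooth base change}, J. Algebra \textbf{172}
(1995).

\bibitem[XZ]{XZ} C.~Xu, Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math.
\textbf{9} (2021).

\end{thebibliography}

\end{document}
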